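\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}

\title[The nonlinear charge transfer model]{Large data scattering for the nonlinear charge transfer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation in dimensions $d\geq3$ with finitely many potentials moving at distinct velocities. For all powers from mass-critical to energy-critical, we prove that every $H^1$ solution has bounded energy, and that it scatters if each potential is repulsive. Neither the data nor the potentials need be small, and the relative speeds need not be large. For intercritical powers and general potentials without bound states or zero resonances, scattering follows once the solutions of each one-center equation tend weakly to zero.
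\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of the defocusing nonlinear Schr\"odinger equation (NLS) in the field of several moving centers. Let $d\geq3$. Fix real-valued Schwartz functions $V_1,\dots,V_N$ on $\R^d$, points $b_1,\dots,b_N$, and \emph{pairwise distinct} velocities $v_1,\dots,v_N$, and set
\[
y_j(t):=b_j+v_jt\qtq{and}V(t,x):=\sum_{j=1}^NV_j(x-y_j(t)).
\]
The operator $-\frac12\Delta+V(t,x)$ is known as the charge transfer Hamiltonian. It describes a light particle interacting with heavy ones whose motion is prescribed. The equation of interest is
\begin{equation}\label{nls}\tag{$\text{NLS}_V$}
i\partial_tu=-\tfrac12\Delta u+V(t,x)u+|u|^{p-1}u,\qquad u(0)=u_0\in H^1(\R^d),
\end{equation}
where throughout
\[
1+\tfrac4d\leq p\leq1+\tfrac4{d-2}.
\]
We call $p$ \emph{intercritical} when both inequalities are strict.

The mass $M(u):=\int|u|^2\,dx$ is conserved. The energy
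\[
E(t):=\int\tfrac12|\nabla u|^2+V|u|^2+\tfrac2{p+1}|u|^{p+1}\,dx
\]
is not; it obeys
\begin{equation}\label{dE}
E'(t)=-\sum_{j=1}^N\int v_j\cdot\nabla V_j(x-y_j(t))\,|u|^2\,dx.
\end{equation}
When only the $j$th potential is present, a Galilean boost turns \eqref{nls} into the autonomous \emph{one-center equation}
\begin{equation}\label{nlsj}\tag{$\text{NLS}_j$}
i\partial_tw=H_jw+|w|^{p-1}w,\qquad H_j:=-\tfrac12\Delta+V_j.
\end{equation}
For $N\geq2$ there is no such frame, and \eqref{dE} by itself yields only $E(t)=O(\langle t\rangle)$.

Put $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$, and let
\[
S^1(I):=(L_t^\infty H_x^1\cap L_t^2W_x^{1,2^*})(I\times\R^d).
\]

\begin{definition}[Solution]
By a \emph{solution} on an interval $I$ we mean a function $u\in C(I;H^1)$ that satisfies the equation in Duhamel form and lies in $S^1(I')$ for each compact $I'\subset I$.
\end{definition}

\begin{definition}[Scattering]
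We say that a solution defined on all of $\R$ \emph{scatters} if $e^{-it\Delta/2}u(t)$ has limits in $H^1$ as $t\to\pm\infty$.
\end{definition}

When $V=0$, all solutions scatter. For intercritical $p$ this is due to Ginibre and Velo \cite{GV}. We will use the results at the two endpoints, which are due to Dodson (mass-critical) and to Colliander--Keel--Staffilani--Takaoka--Tao, Ryckman--Visan, and Visan (energy-critical). Write $q_*=\frac{(d+2)(p-1)}2$.

\begin{theorem}[No potential, \cite{Dodson, CKSTT, RV, Visan}]\label{T:free}
Let $V=0$ and $p\in\{1+\frac4d,1+\frac4{d-2}\}$. If $\|u_0\|_{H^1}\leq A$, then the solution is global and $\|u\|_{L^{q_*}_{t,x}(\R\times\R^d)}\leq C_0(A)$.
\end{theorem}

The \emph{linear} charge transfer model is also well understood. Asymptotic completeness was proved by Yajima \cite{Yajima}, Graf \cite{Graf}, and W\"uller \cite{Wuller}; Graf also proved boundedness of the energy. Dispersive estimates are due to Rodnianski, Schlag, and Soffer \cite{RSS}, and Strichartz estimates to Chen \cite{Chen} and Deng, Soffer, and Yao \cite{DSY}. These give access to small solutions of nonlinear problems. For large solutions of equations with time-dependent and nonlinear interactions, Soffer and Wu \cite{SW} constructed the free channel under a priori assumptions on the solution.

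To our knowledge, two basic questions about large solutions of \eqref{nls} have been open for $N\geq2$: whether their energy stays bounded, and whether they scatter when the centers are repulsive. We answer both.

\begin{theorem}[Boundedness of the energy]\label{T:energy}
For every $u_0\in H^1$, the solution to \eqref{nls} is global and
\begin{equation}\label{H1}
\sup_t\|u(t)\|_{H^1}^2\leq C\bigl(\|u_0\|_{H^1}^2+\|u_0\|_{L^{p+1}}^{p+1}\bigr),
\end{equation}
with $C$ independent of $u_0$.
\end{theorem}

Theorem~\ref{T:energy} requires no sign or spectral condition on the potentials.

\begin{theorem}[Scattering]\label{T:main}
Suppose that $x\cdot\nabla V_j(x)\leq0$ for each $j$. Then every solution to \eqref{nls} scatters, and
\[
\|u\|_{S^1(\R)}\leq C(\|u_0\|_{H^1}).
\]
\end{theorem}

The number of centers is arbitrary, their relative speeds may be as small as one likes, and their trajectories may cross. The velocities must be distinct, however. Potentials at rest relative to one another form a single center, which is typically not repulsive; see \cite{Lafontaine} for the case of two.

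Without repulsivity, large data scattering is not known in general even for \eqref{nlsj}. Our next theorem shows that the interaction between the centers creates no further obstruction.

\begin{theorem}[Reduction to one center]\label{T:reduction}
Let $p$ be intercritical. Suppose that for each $j$,
\begin{itemize}
\item[(i)] $H_j$ has no eigenvalues and no resonance at zero;
\item[(ii)] every $H^1$ solution to \eqref{nlsj} tends weakly to zero as $t\to\infty$.
\end{itemize}
Then every solution to \eqref{nls} belongs to $S^1(\R)$ and scatters.
\end{theorem}

The absence of negative eigenvalues is necessary, for every choice of trajectories.

\begin{theorem}[Capture]\label{T:capture}
Suppose that some $H_j$ has a negative eigenvalue. Then there are $T,\kappa>0$ and a nonempty open set $\mathcal O\subset H^1$ such that every solution with $u(T)\in\mathcal O$ obeys
\[
\int V(t,x)|u(t,x)|^2\,dx\leq-\kappa\qtq{for all}t\geq T.
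\]
In particular, these solutions do not scatter.
\end{theorem}

We do not determine the asymptotic shape of the captured part of the solution.

The difficulty in Theorem~\ref{T:main} is that the Morawetz multiplier \cite{LS} attached to one center has no sign at the others. Moreover, any such estimate needs an $H^1$ bound as input. We address both points with virial weights that are convex jointly in space and time, up to integrable errors.

For Theorem~\ref{T:energy}, the gradient of the weight equals $v_j$ in a cone around the $j$th trajectory. The force term in the virial identity then cancels the work term \eqref{dE}. This is the mechanism of Graf's linear analysis \cite{Graf, Graf2}, and related functionals appear in the multi-soliton theory of Martel, Merle, and Tsai \cite{MMT}. Convexity also gives the nonlinear term a good sign.

For Theorem~\ref{T:main}, we place a rounded conical corner in the weight along each trajectory. Each corner produces a Morawetz estimate at its own center. The error made in cutting it off is, to leading order, the Hessian of a homogeneous function of $(t,x)$, and so is absorbed by the convex background. Homogeneous convex weights were used for $N$-body scattering by Yafaev \cite{Yafaev}, and space-time Morawetz multipliers by Nakanishi \cite{Nakanishi}. We obtain local energy decay for the nonlinear solution, which allows $Vu$ to be treated as a forcing term.

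For Theorem~\ref{T:reduction}, we follow the solution in the frame of one center. The other potentials disappear in the limit, and we use the limiting equation as a black box, as is done for equations with broken symmetries in, for example, \cite{KMVZ}. This gives local decay only on average in time. We upgrade it by an integral inequality in the manner of Morawetz--Strauss \cite{MS} and Ginibre--Velo \cite{GV, GV2}, applying Duhamel's formula separately at each center as in \cite{RSS}. No dispersive estimate for the full linear charge transfer model is used.

Section~\ref{S:prelim} contains the linear estimates, the local theory, and the virial identity. We prove \eqref{H1} in Section~\ref{S:energy} and the Morawetz estimates in Section~\ref{S:morawetz}. Section~\ref{S:bounds} completes the proofs of Theorems~\ref{T:energy} and~\ref{T:main}. Theorems~\ref{T:reduction} and~\ref{T:capture} are proved in Sections~\ref{S:reduction} and~\ref{S:capture}.

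\section{Preliminaries}\label{S:prelim}

Implicit constants may depend on $d$, $p$, the potentials, and the trajectories. Further dependence is shown by subscripts. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and
\[
X_j=x-y_j(t),\qquad F(u)=|u|^{p-1}u,\qquad\rho=|u|^2,\qquad J=\Im(\bar u\nabla u).
\]
The function $\bar u(-t)$ solves \eqref{nls} with each $v_j$ replaced by $-v_j$. It therefore suffices to consider $t\geq0$.

\subsection{Linear estimates}
We use the Strichartz estimates for $e^{it\Delta/2}$, including the endpoint \cite{KT}. The following is needed only in Section~\ref{S:reduction}.

\begin{lemma}[One-center estimates, \cite{JSS, KT}]\label{L:JSS}
If $H_j$ has no eigenvalues and no resonance at zero, then for $2\leq q\leq\infty$,
\[
\|e^{-itH_j}\|_{L^{q'}\to L^q}\lesssim|t|^{-d(\frac12-\frac1q)}\qtq{and}\|e^{-itH_j}f\|_{L_t^2L_x^{2^*}}\lesssim\|f\|_{L^2}.
\]
\end{lemma}

\subsection{Local theory and stability}
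Multiplication by $V(t)$ is bounded on $H^1$ uniformly in $t$, so the usual local theory \cite[Chapter 4]{Cazenave}, \cite{KV} applies to \eqref{nls} and \eqref{nlsj}. Each $u_0\in H^1$ generates a unique maximal solution. It conserves mass, obeys \eqref{dE}, and continues past any finite time $T$ for which $\|u\|_{S^1([0,T))}<\infty$.

If $p<1+\frac4{d-2}$, two more facts hold. A bound $\|u\|_{L^\infty_tH^1_x}\leq A$ implies $\|u\|_{S^1(I)}\lesssim_A1$ for $|I|\leq1$. Also, solutions are unique among distributional solutions in $L_t^\infty H_x^1$.

For all $p$ under consideration, an $H^1$ bound $A$ controls $\partial_tu$ in $H^{-1}$. By interpolation,
\begin{equation}\label{holder}
\|u(t)-u(s)\|_{L^2}\lesssim_A|t-s|^{1/2}.
\end{equation}

\begin{theorem}[Stability, {\cite{TV}, \cite[Section 3]{KV}}]\label{T:stab}
Let $p\in\{1+\frac4d,1+\frac4{d-2}\}$. For all $A,L>0$ there is $\eps>0$ with the following property. Suppose that $i\partial_tu=-\frac12\Delta u+F(u)+e$ on $[t_0,t_1]$, and that on this interval
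\[
\|u\|_{L_t^\infty H_x^1}\leq A,\qquad\|u\|_{L^{q_*}_{t,x}}\leq L,\qquad\|e\|_{L_t^2W_x^{1,2_*}}\leq\eps.
\]
Then the solution $\tilde u$ with $e=0$ and $\tilde u(t_0)=u(t_0)$ obeys $\|u-\tilde u\|_{L^{q_*}_{t,x}}\leq1$ on $[t_0,t_1]$.
\end{theorem}

\subsection{Virial identities}
Solutions satisfy the local conservation laws
\begin{equation}\label{laws}
\begin{aligned}
\partial_t\rho&=-\partial_kJ_k,\\
\partial_tJ_k&=-\partial_l\Re(\partial_k\bar u\,\partial_lu)+\tfrac14\partial_k\Delta\rho-\tfrac{p-1}{p+1}\partial_k|u|^{p+1}-\rho\,\partial_kV,
\end{aligned}
\end{equation}
with repeated coordinate indices summed. Let $a(t,x)$ be smooth and real-valued. Assume that its first and second space-time derivatives, and its spatial derivatives of orders three and four, are bounded. Set
\[
P_a(t):=\int\nabla a\cdot J+(\partial_ta)\rho\,dx.
\]
Integration by parts in \eqref{laws} gives the following identity.

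\begin{lemma}[Space-time virial identity]\label{L:virial}
We have
\[
P_a'(t)=\int Q_a-\tfrac14(\Delta^2a)\rho+\tfrac{p-1}{p+1}(\Delta a)|u|^{p+1}-(\nabla a\cdot\nabla V)\rho\,dx,
\]
where
\[
Q_a:=(\partial_t^2a)\rho+2\nabla\partial_ta\cdot J+(\partial_k\partial_la)\Re(\partial_k\bar u\,\partial_lu).
\]
\end{lemma}

Note that $Q_a$ is the Hermitian form of the space-time Hessian of $a$, evaluated at $(u,-i\nabla u)\in\C^{1+d}$. Write $\nabla^2\Phi[\zeta]=\partial_k\partial_l\Phi\,\bar\zeta_k\zeta_l$. We will use two special cases:
\begin{align}
a&=t\,\Phi(x/t):&Q_a&=t^{-1}\nabla^2\Phi(x/t)\bigl[(\nabla-ix/t)u\bigr],\label{Qhom}\\
a&=\langle X_j\rangle:&Q_a&\geq\langle X_j\rangle^{-3}|(\nabla-iv_j)u|^2.\label{Qmor}
\end{align}
We also record that
\begin{equation}\label{bilap}
-\Delta^2\langle x\rangle=\frac{(d-1)(d-3)}{\langle x\rangle^3}+\frac{6(d-3)}{\langle x\rangle^5}+\frac{15}{\langle x\rangle^7}\geq\frac{15}{\langle x\rangle^7}.
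\end{equation}

\section{The modified energy}\label{S:energy}

Here we prove \eqref{H1} on the maximal interval of existence. Choose $\delta>0$ so that the balls $B(v_j,3\delta)$ are disjoint, and $R$ so that they all lie in $B(0,R)$. We write $\xi=x/t$. Note that
\begin{equation}\label{far}
t\geq1\qtq{and}|\xi-v_j|\geq\delta\qtq{imply}\langle X_j\rangle\gtrsim t.
\end{equation}

Let $\psi$ and $h$ be smooth nondecreasing functions on $[0,\infty)$ with $0\leq\psi(s),h(s)\leq s$, such that
\begin{align*}
\psi(s)&=s\ \text{ for }s\leq R,&\psi&\text{ is constant for }s\geq2R,\\
h(s)&=0\ \text{ for }s\leq\delta,&h(s)&=s\ \text{ for }s\geq2\delta.
\end{align*}
Put $\phi(s)=\int_s^\infty(\tau-h(\tau))\,d\tau$ and define
\begin{equation}\label{Phi}
\Psi(\xi):=\int_0^{|\xi|}\psi(s)\,ds,\qquad\Phi(\xi):=\Psi(\xi)+\sum_{j=1}^N\phi(|\xi-v_j|)-\phi(0).
\end{equation}
The function $\Psi$ is smooth and convex, and equals $\frac12|\xi|^2$ on $B(0,R)$. On $B(v_j,3\delta)$ we have
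\[
\Phi(\xi)=v_j\cdot\xi-\tfrac12|v_j|^2+\int_0^{|\xi-v_j|}h(s)\,ds.
\]
Hence $\Phi$ is also smooth and convex, and
\begin{equation}\label{flat}
\nabla\Phi=v_j\qtq{on}B(v_j,\delta).
\end{equation}
For large $|\xi|$, both $\Psi$ and $\Phi$ are affine functions of $|\xi|$. The weights $t\Psi(x/t)$ and $t\Phi(x/t)$ are therefore allowed in Lemma~\ref{L:virial} for $t\geq1$.

For $t\geq1$, define the modified energy
\[
\K(t):=E(t)-P_a(t),\qtq{where}a(t,x)=t\,\Phi(x/t).
\]

\begin{lemma}[Coercivity]\label{L:coercive}
There is a bounded function $\Gamma\geq0$, vanishing on each $B(v_j,\delta)$, such that
\[
\K(t)=\int\tfrac12\bigl|(\nabla-i\nabla\Phi(\xi))u\bigr|^2+\bigl(\Gamma(\xi)+V\bigr)\rho+\tfrac2{p+1}|u|^{p+1}\,dx.
\]
\end{lemma}

\begin{proof}
Completing the square gives the formula with
\[
\Gamma=\xi\cdot\nabla\Phi-\Phi-\tfrac12|\nabla\Phi|^2,\qtq{so that}\nabla\Gamma=(\nabla^2\Phi)(\xi-\nabla\Phi).
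\]
On $B(v_j,3\delta)$, $\Gamma$ is a function of $s=|\xi-v_j|$. It vanishes for $s\leq\delta$ and has derivative $h'(s)(s-h(s))\geq0$. On the rest of $B(0,R)$, it equals $\phi(0)\geq0$. For $s=|\xi|\geq R$, it is radial with derivative $\psi'(s)(s-\psi(s))\geq0$, and this derivative vanishes for $s\geq2R$.
\end{proof}

\begin{proposition}[Almost monotonicity]\label{P:mono}
For $t\geq1$ in the interval of existence,
\begin{equation}\label{mono}
\K'(t)\leq C_1t^{-2}M(u).
\end{equation}
Moreover, \eqref{H1} holds with the supremum taken over the interval of existence.
\end{proposition}

\begin{proof}
By convexity and \eqref{Qhom}, we have $Q_a\geq0$ and $\Delta a\geq0$. Thus \eqref{dE} and Lemma~\ref{L:virial} give
\[
\K'(t)\leq\int\Bigl[\tfrac14\Delta^2a+\sum_j(\nabla\Phi(\xi)-v_j)\cdot\nabla V_j(X_j)\Bigr]\rho\,dx.
\]
Here $\Delta^2a=O(t^{-3})$. By \eqref{flat} and \eqref{far}, each term of the sum is $O(t^{-2})$. This proves \eqref{mono}.

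Since $\nabla\Phi$, $\Gamma$, and $V$ are bounded, there is a constant $C$ for which both $\K(t)+CM(u)$ and $E(t)+CM(u)$ are comparable to $\|u(t)\|_{H^1}^2+\|u(t)\|_{L^{p+1}}^{p+1}$. To obtain \eqref{H1}, integrate \eqref{dE} on $[0,1]$ and \eqref{mono} thereafter.
\end{proof}

From now on, $A$ denotes a bound for $\sup_t\|u(t)\|_{H^1}$ that depends only on $\|u_0\|_{H^1}$.

\section{Morawetz estimates}\label{S:morawetz}

Let $u$ be a solution on $[0,T)$, where $T\leq\infty$. The potentials are arbitrary in this section. We measure the failure of repulsivity by
\[
B(T):=\sum_j\int_0^T\!\!\int\bigl(X_j\cdot\nabla V_j(X_j)\bigr)_+\,\rho\,dx\,dt.
\]

\begin{proposition}[Local energy decay]\label{P:LED}
We have
\[
\sum_j\int_0^T\!\!\int\frac{|\nabla u|^2+|u|^2}{\langle X_j\rangle^7}\,dx\,dt\lesssim_A1+B(T).
\]
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(B(0,2\delta))$ equal $1$ on $B(0,\delta)$, and put $\Theta(\xi)=\chi(\xi)|\xi|$. Choose $\Lambda>0$ so that $\nabla^2\Theta\geq-\Lambda$ on $\{\delta\leq|\xi|\leq2\delta\}$. With $\Psi$ as in \eqref{Phi}, define for $t\geq1$
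\[
a(t,x):=\Lambda t\,\Psi(\xi)+\sum_j\chi(\xi-v_j)\langle X_j\rangle.
\]
Since $\langle X_j\rangle\lesssim t$ on the support of the $j$th cutoff, this weight is allowed in Lemma~\ref{L:virial}, and $|P_a(t)|\lesssim_A1$. That lemma and \eqref{dE} give
\begin{equation}\label{LED1}
\frac d{dt}\bigl(P_a-\Lambda E\bigr)=\int D-\sum_j(\nabla a-\Lambda v_j)\cdot\nabla V_j(X_j)\,\rho\,dx,
\end{equation}
where
\[
D:=Q_a-\tfrac14(\Delta^2a)\rho+\tfrac{p-1}{p+1}(\Delta a)|u|^{p+1}.
\]
Write $n=|\nabla u|^2+|u|^2+|u|^{p+1}$. We claim that
\begin{equation}\label{LED2}
D\geq\sum_j\Bigl[\frac{|(\nabla-iv_j)u|^2}{\langle X_j\rangle^3}+\frac{15\,\rho}{4\langle X_j\rangle^7}\Bigr]-Ct^{-2}n.
\end{equation}
By \eqref{far}, the $j$th bracket is $O(t^{-3}n)$ unless $|\xi-v_j|<\delta$. We consider three regions.

If $|\xi-v_j|>2\delta$ for all $j$, then $a=\Lambda t\Psi(\xi)$. Hence $Q_a\geq0$, $\Delta a\geq0$, and $\Delta^2a=O(t^{-3})$, which gives \eqref{LED2}.

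If $|\xi-v_j|<\delta$ for some $j$, then $a=\Lambda t\Psi(\xi)+\langle X_j\rangle$. Here \eqref{LED2} follows from \eqref{Qhom}, \eqref{Qmor}, and \eqref{bilap}.

Finally, suppose $\delta\leq|\xi-v_j|\leq2\delta$ for some $j$. Then
\[
a=t\bigl[\Lambda\Psi(\xi)+\Theta(\xi-v_j)\bigr]+\chi(\xi-v_j)\,\gamma_j(x-v_jt),
\]
where $\gamma_j(x):=\langle x-b_j\rangle-|x|$. By the choice of $\Lambda$, the function in square brackets has nonnegative Hessian in this region. Also $|\partial^\alpha\gamma_j(x)|\lesssim_\alpha|x|^{-|\alpha|}$ for $|x|\geq\delta$, so the space-time derivatives of order $m$ of the last term are $O(t^{-m})$. Using \eqref{Qhom}, we find
\[
Q_a\geq-Ct^{-2}n,\qquad\Delta a\geq-Ct^{-2},\qquad\Delta^2a=O(t^{-3}).
\]
This completes the proof of \eqref{LED2}.

We turn to the sum in \eqref{LED1}. Where $|\xi-v_j|\geq\delta$, its $j$th term is $O(t^{-2}\rho)$ by \eqref{far}. Where $|\xi-v_j|<\delta$, we have
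\[
\nabla a-\Lambda v_j=\frac{X_j}{\langle X_j\rangle}+\Lambda\frac{X_j+b_j}t.
\]
Thus, at every point,
\[
(\nabla a-\Lambda v_j)\cdot\nabla V_j(X_j)\leq\bigl(X_j\cdot\nabla V_j(X_j)\bigr)_++Ct^{-1}\langle X_j\rangle^{-7}+Ct^{-2}.
\]
There is $T_0\geq1$, independent of $u$, such that for $t\geq T_0$ the middle term is at most $\langle X_j\rangle^{-7}$. It is then absorbed by \eqref{LED2}.

Now integrate \eqref{LED1} from $T_0$ onward, using $|P_a|+|E|+\int n\,dx\lesssim_A1$ and $|\nabla u|^2\lesssim|(\nabla-iv_j)u|^2+\rho$. The times $t\leq T_0$ contribute $O_A(1)$ by the $H^1$ bound.
\end{proof}

Away from the centers we use the interaction Morawetz argument of \cite{CKSTT0}. Set
\[
\sigma(t):=\sup_{y\in\R^d}\int_{|x-y|\leq1}|u(t,x)|^2\,dx.
\]
By \eqref{holder}, $|\sigma(t)-\sigma(s)|\lesssim_A|t-s|^{1/2}$. Summing the Gagliardo--Nirenberg inequality over unit cubes gives $\|u\|_{L^{2+4/d}}^{2+4/d}\lesssim\sigma^{2/d}\|u\|_{H^1}^2$. By interpolation, for each $2<q<2^*$ there is $c(q)>0$ with
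\begin{equation}\label{lions}
\|u(t)\|_{L^q}\lesssim_{A,q}\sigma(t)^{c(q)}.
\end{equation}

\begin{lemma}[Interaction Morawetz estimate]\label{L:IM}
We have
\[
\int_0^T\sigma(t)^2\,dt\lesssim_A1+\int_0^T\!\!\int|\nabla V|\,\rho\,dx\,dt.
\]
\end{lemma}

\begin{proof}
Let $a(x)=\langle x\rangle$ and
\[
I(t)=\iint\rho(y)\,\nabla a(x-y)\cdot J(x)\,dx\,dy,
\]
so that $|I|\leq A^4$. By \eqref{laws}, with $a$ evaluated at $x-y$,
\begin{align*}
I'(t)&=\iint\partial_k\partial_la\,\bigl[\rho(y)\Re(\partial_k\bar u\,\partial_lu)(x)-J_k(x)J_l(y)\bigr]\,dx\,dy\\
&\quad+\iint\rho(y)\bigl[-\tfrac14(\Delta^2a)\rho+\tfrac{p-1}{p+1}(\Delta a)|u|^{p+1}-(\nabla a\cdot\nabla V)\rho\bigr](x)\,dx\,dy.
\end{align*}
Put $\nu=J/\rho$ where $\rho>0$ and $\nu=0$ elsewhere. As matrices, $\Re(\partial_k\bar u\,\partial_lu)\geq\rho\,\nu_k\nu_l$. After symmetrizing in $x$ and $y$, the first line is therefore at least
\[
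\tfrac12\iint\rho(x)\rho(y)\,\nabla^2a\,[\nu(x)-\nu(y)]\,dx\,dy\geq0.
\]
By \eqref{bilap}, the second line is at least $c\,\sigma(t)^2-M(u)\int|\nabla V|\rho\,dx$. Integrating in time proves the lemma.
\end{proof}

\section{Space-time bounds}\label{S:bounds}

We now show that $B(T)$ controls the solution.

\begin{proposition}[Scattering criterion]\label{P:criterion}
Let $u$ be a solution on $[0,T)$, where $T\leq\infty$, and suppose $B(T)\leq B<\infty$. Then $\|u\|_{S^1([0,T))}\leq C(A,B)$. If $T=\infty$, then $e^{-it\Delta/2}u(t)$ converges in $H^1$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Proposition~\ref{P:LED}, H\"older's inequality, and Lemma~\ref{L:IM} give
\begin{equation}\label{forcing}
\|Vu\|_{L_t^2W_x^{1,2_*}([0,T)\times\R^d)}+\int_0^T\sigma^2\,dt\lesssim_{A,B}1.
\end{equation}
We work on $I=[0,T']$ with $T'<T$, where all the norms below are finite. Our bounds will not depend on $T'$.

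\emph{Intercritical $p$.} The exponent $q=\frac{d(p-1)}2$ lies in $(2,2^*)$. By H\"older's inequality and \eqref{lions}, there is $c>0$ with
\begin{equation}\label{Fend}
\|F(u(t))\|_{W^{1,2_*}}\lesssim\|u(t)\|_{L^q}^{p-1}\|u(t)\|_{W^{1,2^*}}\lesssim_A\sigma(t)^c\,\|u(t)\|_{W^{1,2^*}}.
\end{equation}
Let $\eta>0$. By \eqref{forcing} and the H\"older continuity of $\sigma$, the set $\{\sigma>\eta\}$ is covered by at most $C(A,B,\eta)$ intervals of length at most one. On each of them the $S^1$ norm is $O_A(1)$. The Strichartz estimates, \eqref{forcing}, and \eqref{Fend} now give
\[
\|u\|_{S^1(I)}\leq C(A,B,\eta)+C(A)\,\eta^c\,\|u\|_{S^1(I)}.
\]
Taking $\eta=\eta(A)$ small proves the bound.

\emph{Endpoint $p$.} Let $C_0(A)$ be as in Theorem~\ref{T:free}, and let $\eps$ be given by Theorem~\ref{T:stab} with $L=C_0(A)+2$. By \eqref{forcing}, we may divide $I$ into at most $C(A,B)$ intervals $[t_0,t_1]$ on which $\|Vu\|_{L_t^2W_x^{1,2_*}}\leq\eps$.

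Suppose $t\in[t_0,t_1]$ and the $L^{q_*}_{t,x}$ norm of $u$ on $[t_0,t]$ is at most $C_0(A)+2$. Then Theorems~\ref{T:free} and~\ref{T:stab} show that it is at most $C_0(A)+1$. By continuity in $t$, the latter bound holds on all of $[t_0,t_1]$. Hence $\|u\|_{L^{q_*}_{t,x}(I\times\R^d)}\lesssim_{A,B}1$.

With $m=\frac{2(d+2)}d$, H\"older's inequality gives
\begin{equation}\label{Fdiag}
\|F(u)\|_{L_t^{m'}W_x^{1,m'}}\lesssim\|u\|_{L^{q_*}_{t,x}}^{p-1}\|u\|_{L_t^mW_x^{1,m}}\lesssim\|u\|_{L^{q_*}_{t,x}}^{p-1}\|u\|_{S^1}.
\end{equation}
Subdivide $I$ again so that the $L^{q_*}_{t,x}$ norm is small on each piece. The Strichartz estimates and \eqref{forcing} bound the $S^1$ norm on each piece, and so on $I$.

Finally, let $T=\infty$. By \eqref{forcing} and either \eqref{Fend} or \eqref{Fdiag}, the functions $Vu$ and $F(u)$ and their gradients have finite dual Strichartz norms on $[0,\infty)$. Thus $e^{-it\Delta/2}u(t)$ is Cauchy in $H^1$.
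\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:energy} and~\ref{T:main}]
For finite $T$ we have $B(T)\lesssim T\,M(u)$. Proposition~\ref{P:criterion} therefore excludes blowup in finite time. Together with Proposition~\ref{P:mono}, this proves Theorem~\ref{T:energy}.

If each $V_j$ is repulsive, then $B(\infty)=0$, and Theorem~\ref{T:main} follows from Proposition~\ref{P:criterion}.
\end{proof}

\section{Reduction to one center}\label{S:reduction}

Throughout this section we assume the hypotheses of Theorem~\ref{T:reduction} and fix a solution $u$. Constants may depend on $A$. Set
\[
\ell_j(t):=\|\langle X_j\rangle^{-d}u(t)\|_{L^2}\qtq{and}\ell:=\sum_j\ell_j.
\]
Since $B(\infty)\lesssim\int_0^\infty\ell^2\,dt$, Proposition~\ref{P:criterion} reduces the theorem to showing that $\ell\in L^2(0,\infty)$.

\subsection{The limiting equations}
Hypothesis (ii) enters only through the next lemma.

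\begin{lemma}[Decay on average]\label{L:mean}
As $T\to\infty$, we have $\int_0^T(\ell^2+\sigma^2)\,dt=o(T)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:IM}, it suffices to treat each $\ell_j$. Fix $j$ and $\eps>0$. We claim that there is $n$ such that for every $t\geq n$,
\begin{equation}\label{window}
\int_t^{t+L}\ell_j^2\,ds\leq\eps L\qtq{for some}L\in[1,n].
\end{equation}
Placing such intervals end to end gives $\limsup T^{-1}\int_0^T\ell_j^2\,dt\leq\eps$, which suffices.

If the claim fails, then there are $t_n\geq n$ with $\int_{t_n}^{t_n+L}\ell_j^2\,ds>\eps L$ for all $L\in[1,n]$. The function
\[
u_j(t,x):=e^{-i(v_j\cdot x+|v_j|^2t/2)}\,u(t,x+y_j(t))
\]
is bounded in $H^1$ and solves
\[
i\partial_tu_j=H_ju_j+F(u_j)+\sum_{k\neq j}V_k\bigl(x+y_j(t)-y_k(t)\bigr)u_j.
\]
In particular, it obeys \eqref{holder}. By the Rellich and Arzel\`a--Ascoli theorems, a subsequence of $u_j(t_n+\cdot)$ converges in $C_{\mathrm{loc}}(\R;L^q_{\mathrm{loc}})$, for all $2\leq q<2^*$, to some $w\in L_t^\infty H_x^1$.

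The velocities are distinct, so the potentials with $k\neq j$ tend to zero locally uniformly. Thus $w$ solves \eqref{nlsj} in the sense of distributions. By uniqueness, it is the $H^1$ solution with data $w(0)$. Passing to the limit also gives
\[
\int_0^L\|\langle x\rangle^{-d}w(s)\|_{L^2}^2\,ds\geq\eps L\qtq{for all}L\geq1.
\]
However, (ii) and the $H^1$ bound imply that the integrand tends to zero. This contradiction proves \eqref{window}.
\end{proof}

\subsection{An integral inequality}
For exponents $2<r<2^*<\mu<\infty$ to be chosen, let
\[
Z=L^r+L^\mu,\qquad Z'=L^{r'}\cap L^{\mu'},\qquad z(t)=\|u(t)\|_Z.
\]
The function $z$ is bounded and continuous. We have $L^{2^*}\hookrightarrow Z$, and by H\"older's inequality,
\begin{equation}\label{weights}
\|V_j(X_j)f\|_{Z'}\lesssim\|\langle X_j\rangle^{-d}f\|_{L^2}\lesssim\|f\|_Z.
\end{equation}

\begin{lemma}[Superlinear estimate]\label{L:super}
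If $r$ and $\mu$ are close enough to $2^*$, then there is $\theta>0$ such that $\|F(u(t))\|_{Z'}\lesssim z(t)^{1+\theta}$.
\end{lemma}

\begin{proof}
Let $q\in\{pr',p\mu'\}$, and define $\vartheta$ by $\frac1q=\frac{1-\vartheta}2+\frac\vartheta\mu$. When $r=\mu=2^*$ we have $\vartheta=\frac d2-\frac{d+2}{2p}$. This number lies in $(\frac1p,1)$ exactly when $p$ is intercritical. For $r$ and $\mu$ near $2^*$ we therefore have, for both values of $q$,
\[
p\vartheta>1\qtq{and}\lambda\vartheta<1-\vartheta,\qtq{where}\lambda:=d(\tfrac1r-\tfrac1\mu).
\]

Let $u=\sum_{K\geq1}u_K$ be an inhomogeneous dyadic Littlewood--Paley decomposition. By Bernstein's inequality,
\[
\|u_K\|_{L^\mu}\lesssim K^\lambda z\qtq{and}\|u_K\|_{L^2}\lesssim K^{-1}.
\]
Interpolating and summing over $K$ gives $\|u\|_{L^q}\lesssim z^\vartheta$. Now raise this to the power $p$ and use that $z$ is bounded.
\end{proof}

Fix such $r$ and $\mu$. Let $U_j(t,s)$ be the propagator of $-\frac12\Delta+V_j(x-y_j(t))$. It is obtained from $e^{-i(t-s)H_j}$ by Galilean transformations. Hence it is uniformly bounded on $H^1$ and obeys the estimates of Lemma~\ref{L:JSS}. In particular, for $t>s$,
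\begin{equation}\label{kernel}
\|e^{i(t-s)\Delta/2}\|_{Z'\to Z}+\|U_j(t,s)\|_{Z'\to Z}\lesssim\omega(t-s),
\end{equation}
where
\[
\omega(\tau):=\min\bigl\{\tau^{-d(\frac12-\frac1r)},\tau^{-d(\frac12-\frac1\mu)}\bigr\}.
\]
Since $r<2^*<\mu$, we have $\omega\in L^1(0,\infty)$.

The next lemma uses the energy bound to show that little can pass from one center to another in bounded time. It is important that the bound is square integrable in $t$.

\begin{lemma}[Decoupling]\label{L:cross}
Let $j\neq k$ and $L\geq1$. For $0\leq s\leq t\leq s+L$,
\[
\bigl\|\langle x-y_j(t)\rangle^{-d}\,U_j(t,s)\bigl[V_k(\cdot-y_k(s))u(s)\bigr]\bigr\|_{L^2}\lesssim_L\langle t\rangle^{-1}.
\]
\end{lemma}

\begin{proof}
Fix $s$, and put $y=y_k(s)$ and $f(t)=U_j(t,s)[V_k(\cdot-y)u(s)]$. Then $\|f(t)\|_{H^1}\lesssim1$ and $\|\langle x-y\rangle f(s)\|_{L^2}\lesssim1$. Local conservation of mass gives
\[
\tfrac d{dt}\|\langle x-y\rangle f(t)\|_{L^2}^2\leq2\|\langle x-y\rangle f(t)\|_{L^2}\|\nabla f(t)\|_{L^2},
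\]
and so $\|\langle x-y\rangle f(t)\|_{L^2}\lesssim L$. The claim follows because
\[
\langle x-y_j(t)\rangle^{-d}\langle x-y\rangle^{-1}\lesssim\langle y_j(t)-y_k(s)\rangle^{-1}\lesssim_L\langle t\rangle^{-1}.\qedhere
\]
\end{proof}

Let $\G$ be the space of bounded functions in $L^2(0,\infty)$ that tend to zero at infinity. We extend functions on $(0,\infty)$ by zero. Convolution with an element of $L^1(0,\infty)$ preserves $\G$.

\begin{proposition}[Integral inequality]\label{P:ineq}
There are $g\in\G$ and nonnegative $\omega_1,\omega_2\in L^1(0,\infty)$, with $\|\omega_2\|_{L^1}\leq\frac14$, such that
\begin{equation}\label{ineq}
z\leq g+\omega_1*z^{1+\theta}+\omega_2*z.
\end{equation}
\end{proposition}

\begin{proof}
The functions $\|e^{it\Delta/2}u_0\|_Z$ and $\|U_j(t,0)u_0\|_Z$ belong to $\G$. Indeed, they are square integrable by the endpoint Strichartz estimate. They tend to zero by the dispersive estimate and the density of Schwartz functions in $H^1$.

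Duhamel's formula for the free evolution, \eqref{weights}, \eqref{kernel}, and Lemma~\ref{L:super} give
\begin{equation}\label{ineq1}
z\leq g_0+C\,\omega*(\ell+z^{1+\theta}),\qquad g_0\in\G.
\end{equation}

To estimate $\ell_j$, we write instead
\[
u(t)=U_j(t,0)u_0-i\int_0^tU_j(t,s)\Bigl[F(u(s))+\sum_{k\neq j}V_k(\cdot-y_k(s))u(s)\Bigr]\,ds.
\]
For the terms containing $V_k$, use Lemma~\ref{L:cross} when $t-s\leq L$, and \eqref{weights} and \eqref{kernel} otherwise. Summing over $j$ yields
\begin{equation}\label{ineq2}
\ell\leq g_L+C\,\omega*z^{1+\theta}+C\,(\omega1_{(L,\infty)})*z,\qquad g_L\in\G,
\end{equation}
with $C$ independent of $L$.

Inserting \eqref{ineq2} into \eqref{ineq1} gives \eqref{ineq} with $\omega_2=C^2\,\omega*(\omega1_{(L,\infty)})$. For $L$ large, $\|\omega_2\|_{L^1}\leq\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reduction}]
We first show that $z(t)\to0$. Let $\eps>0$ be any number with $\|\omega_1\|_{L^1}\eps^\theta\leq\frac14$. Choose $L$ so large that
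\[
\int_L^\infty\bigl(\omega_1(\tau)\|z\|_{L^\infty}^{1+\theta}+\omega_2(\tau)\|z\|_{L^\infty}\bigr)\,d\tau\leq\tfrac\eps8.
\]

For each $\eta>0$ there are arbitrarily large $T$ such that $\sigma<\eta$ on $[T-L,T]$. Otherwise the uniform continuity of $\sigma$ would make $\int_0^T\sigma^2\,dt$ grow linearly, contrary to Lemma~\ref{L:mean}. Since $z\leq\|u\|_{L^r}$, \eqref{lions} allows us to choose $T>L$ with
\[
z<\eps\ \text{ on }[T-L,T]\qtq{and}g\leq\tfrac\eps8\ \text{ on }[T,\infty).
\]
If there were a first time $t>T$ with $z(t)=\eps$, then \eqref{ineq} would give
\[
\eps=z(t)\leq\tfrac\eps8+\tfrac\eps8+\tfrac\eps4+\tfrac\eps4,
\]
which is false. Hence $z<\eps$ on $[T,\infty)$, and so $z(t)\to0$.

Keep one such $\eps$ and $T$. Applying Young's inequality to \eqref{ineq}, we find for every finite $T'$ that
\[
\|z\|_{L^2(0,T')}\leq\|g\|_{L^2}+\|\omega_1\|_{L^1}\|z^{1+\theta}\|_{L^2(0,T)}+\tfrac12\|z\|_{L^2(0,T')}.
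\]
Thus $z\in L^2(0,\infty)$. By \eqref{weights}, $\ell\in L^2(0,\infty)$, and Proposition~\ref{P:criterion} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T:capture}}\label{S:capture}

Suppose $H_j$ has a negative eigenvalue. Then $\langle H_j\varphi,\varphi\rangle<0$ for some $\varphi\in C_c^\infty(\R^d)$. After multiplying $\varphi$ by a small constant, we may assume that
\[
-2\kappa:=\int\tfrac12|\nabla\varphi|^2+V_j|\varphi|^2+\tfrac2{p+1}|\varphi|^{p+1}\,dx<0.
\]
At a time $T\geq1$, consider the datum $e^{iv_j\cdot x}\varphi(x-y_j(T))$. For large $T$ it is supported where $|x/T-v_j|<\delta$. By \eqref{flat} and Lemma~\ref{L:coercive}, its modified energy tends to $-2\kappa$ as $T\to\infty$.

Hence, for some large $T$, the set $\mathcal O$ of data $u(T)\in H^1$ satisfying
\[
\K(T)+C_1T^{-1}M(u)<-\kappa
\]
is nonempty. It is also open. For such data, Lemma~\ref{L:coercive} and \eqref{mono} give
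\[
\int V(t,x)|u(t,x)|^2\,dx\leq\K(t)\leq-\kappa\qtq{for all}t\geq T.
\]
A scattering solution tends to zero in $L^q$ for $2<q<2^*$, so for it the left-hand side tends to zero. Therefore no solution with $u(T)\in\mathcal O$ scatters. \qed

\end{document}
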